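# A sharp Hausdorff measure criterion for geometric finiteness of Kleinian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chang, Qing and Yang proved that a conformally finite Kleinian group on $S^n$ is geometrically finite if its limit set has Hausdorff dimension less than $n$. For $n\ge3$ we show that it is enough for the non-conical limit points to have measure zero for the gauge $r^n\sqrt{\log\frac1r\,\log\log\log\frac1r}$, and we show that this gauge is optimal. We assume neither finite generation nor a bound on the injectivity radius. We also prove a version for $n=2$ with a larger gauge. It follows that the escaping geodesics have full Hausdorff dimension in every hyperbolic manifold of infinite volume and dimension at least three.

## 1. Introduction

Let $n\ge2$, and let $\Gamma$ be a non-elementary, torsion-free, discrete group of isometries of $\mathbb H=\mathbb H^{n+1}$. Put $M=\mathbb H/\Gamma$. Let $\Lambda\subset S^n$ be the limit set and $\Lambda_{nc}$ the set of non-conical limit points. The domain of discontinuity $\Omega=S^n\setminus\Lambda$ is allowed to be empty.

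Move a parabolic fixed point to $\infty$. Its stabilizer $\Gamma_\infty$ acts by Euclidean isometries on $\mathbb R^n$, and cocompactly on an invariant affine subspace $F$. A *standard cusp* is a set $\{z:\operatorname{dist}(z,F)\ge r\}$ that is contained in $\Omega$. Following [CQY], $\Gamma$ is *conformally finite* if $\Omega/\Gamma$ is the union of a compact set and the images of finitely many standard cusps.

If $\dim F=n-1$, the set $\{\operatorname{dist}(z,F)\ge r\}$ consists of two half-spaces. We call either of them a *one-sided cusp* if it lies in $\Omega$. We call $\Gamma$ *weakly conformally finite* if the definition above holds with one-sided cusps also allowed. Groups with $\Omega=\emptyset$ satisfy both definitions.

Put $\psi(t)=\sqrt{t\log\log t}$ for $t\ge16$ and $\psi(t)=\psi(16)$ for $t\le 16$. Let $\mathcal H^\varphi$ be Hausdorff measure for the gauge
$$\varphi(r)=r^n\,\psi\big(\log\tfrac1r\big).$$

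### Known results

Suppose that $\Gamma$ is geometrically infinite.

* If $\Gamma$ is conformally finite, then $\dim\Lambda=n$. This is due to Bishop and Jones [BJ1] for $n=2$, where analytic finiteness suffices, and to Chang, Qing and Yang [CQY, Theorem 0.1] in general.
* For $n=2$, assuming also that the injectivity radius is bounded below, Bishop and Jones [BJ2] proved $\mathcal H^\varphi(\Lambda)>0$. Their work builds on Sullivan [Su2].
* Fernández and Melián [FM] proved that escaping geodesics have full dimension on hyperbolic surfaces of infinite area.
* Mj and Yang [MY] proved $\dim\Lambda_{nc}=2$ for finitely generated groups when $n=2$, after partial results in [BJ2, Go, KL2]. They also obtained full dimension for infinite regular covers of finite-volume manifolds.
* In general, $\Lambda_{nc}$ is known to be uncountable [KL1, YY].

### New results

**Theorem A.** *Let $n\ge3$. If $\Gamma$ is weakly conformally finite and geometrically infinite, then $\mathcal H^\varphi(\Lambda_{nc})>0$.*

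**Theorem B.** *For every $n\ge3$ there is a geometrically infinite $\Gamma$, with $\Omega/\Gamma$ compact and non-empty, such that $0<\mathcal H^\varphi(\Lambda)<\infty$. Hence $\varphi$ cannot be replaced in Theorem A by any gauge that is $o(\varphi)$, even if $\Lambda_{nc}$ is replaced by $\Lambda$.*

**Theorem C.** *Let $n=2$. If $\Gamma$ is conformally finite and geometrically infinite, then $\Lambda_{nc}$ has positive measure for the gauge $r^2(\log\frac1r)^p$, for every $p>1$.*

For a geometrically finite group, $\Lambda_{nc}$ is countable [Bo], and $\dim\Lambda<n$ if $\Omega\neq\emptyset$ [Su3, Tu]. So Theorem A gives the following sharp form of the Chang–Qing–Yang theorem.

**Corollary D.** *Let $n\ge3$, and let $\Gamma$ be conformally finite with $\Omega\ne\emptyset$. Then*
$$\Gamma\text{ is geometrically finite}\iff\mathcal H^\varphi(\Lambda)=0\iff\mathcal H^\varphi(\Lambda_{nc})=0 .$$

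We also obtain the Fernández–Melián theorem in all higher dimensions.

**Corollary E.** *Let $M$ be any complete hyperbolic manifold of infinite volume and dimension $n+1\ge3$. The directions at a point whose geodesic rays eventually leave every compact set form a set of Hausdorff dimension $n$. If $n\ge3$, this set has positive $\mathcal H^\varphi$-measure.*

Indeed, this set is $\Omega\cup\Lambda_{nc}$. If $\Omega\neq\emptyset$, there is nothing to prove. If $\Omega=\emptyset$, infinite volume implies geometric infiniteness [Bo], and Theorems A and C apply.

For $n=2$ we do not determine the optimal gauge, and we do not treat one-sided cusps.

### Method

As in [Su2, BJ2], we construct a positive, essentially harmonic function $u$ on $M$ and bound its growth along typical paths. Gauges of this type go back to Makarov [Ma].

The difficulty is that $|\nabla u|$ can be unbounded in the thin part. We control it by differentiating $u$ along Killing fields and comparing with a function $\rho$ that measures thinness. The averaging inequality for $\rho$ is of the kind used in [EM, GLM], but we need specific exponents and prove it directly.

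**Notation.** Fix $o\in\mathbb H$, the centre of the ball model. Upper half-space coordinates are $(z,y)\in\mathbb R^n\times(0,\infty)$. Functions on $M$ are identified with $\Gamma$-invariant functions on $\mathbb H$. The mean of $f$ over the sphere $S(x,R)\subset\mathbb H$ is $A_Rf(x)$. Brownian motion $X_t$ on $\mathbb H$ has generator $\Delta$ and law $\mathbb P_x$. Constants $c,C$ may depend on $\Gamma$.

If $n\ge3$, put $\beta=1.01$. If $n=2$, fix $p>1$ and put $\epsilon=(1-1/p)/3$ and $\beta=1+\epsilon/2$.

## 2. The thin part

For a Killing field $K\in\mathfrak{so}(n+1,1)$, put
$$\|K\|_x^2=|K(x)|^2+\tfrac12|\nabla K(x)|^2=2|K(x)|^2-\tfrac12\operatorname{tr}K^2 .\tag{2.1}$$
This is half the sum of the squared entries of the matrix $K$ in a Lorentz frame based at $x$. It satisfies $\|K\|_{x'}\le e^{d(x,x')}\|K\|_x$. Define
$$\rho(x)=\max\Big(1,\ \sup\{\|K\|_x^{-1}:K\ne0,\ \exp K\in\Gamma\}\Big).$$
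Then $\rho$ is finite and $\Gamma$-invariant, and $\log\rho$ is $1$-Lipschitz.

Since $\exp K$ moves $x$ by at most $\|K\|_x$, the function $\rho$ is bounded wherever the injectivity radius is bounded below. Conversely, a bound on $\rho(x)$ bounds the multiplicity of the projection $B(x,1)\to M$, by a packing argument in $\operatorname{Isom}\mathbb H$.

Given $x$ and $\xi\in S^n$, let $\eta_\xi$ be the height $y$ in coordinates with $\xi=\infty$ and $x=(0,1)$. A *model function at $x$* is either some $\eta_\xi$, or a function $\cosh d(x,\Pi)/\cosh d(\cdot,\Pi)$, where $\Pi$ is a totally geodesic subspace of positive dimension and codimension at least two.

**Lemma 2.1.** *There is $\epsilon_0=\epsilon_0(n)\in(0,1)$ with the following property. If $\rho(x)>e^{2R}/\epsilon_0$, there are at most $n$ model functions $m_i$ at $x$ such that*
$$\rho\le2\rho(x)\max_i m_i\quad\text{on }S(x,R).$$
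*If $n=2$, then $\rho\le2\rho(x)(\eta_\xi\eta_{\xi'})^{1/2}$ on $S(x,R)$ for some $\xi,\xi'$, possibly equal.*

*Proof.* Let $\mathcal K=\{K:\exp K\in\Gamma,\ \|K\|_x\le\epsilon_0\}$. On $S(x,R)$ we have $\rho>e^R/\epsilon_0$, so only elements of $\mathcal K$ matter in computing $\rho$ there.

By the Zassenhaus–Kazhdan–Margulis theorem [Ra, Theorem 8.16], for small $\epsilon_0$ the set $\exp\mathcal K$ lies in a connected nilpotent Lie subgroup. Such a subgroup fixes a point of $\mathbb H\cup S^n$. Since $\Gamma$ is discrete and torsion-free, this point is on $S^n$, and we take it to be $\infty$.

The Lie algebra of the subgroup consists of fields $z\mapsto Lz+b$ with $L\in\mathbb R\oplus\mathfrak{so}(n)$. These matrices are normal, and nilpotency forces them to commute. The bracket of two such fields is therefore a translation by a vector in $\operatorname{im}L+\operatorname{im}L'$. By nilpotency, this vector also lies in $\ker L\cap\ker L'$, so it is zero. Thus the subgroup is abelian. Each $K\in\mathcal K$ is a power series in $\exp K$, so the elements of $\mathcal K$ commute and fix $\infty$.

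Let $W_0$ be the common kernel of their linear parts. Some linear combination of these linear parts is invertible on $W_0^\perp$. The components of the fields on $W_0^\perp$ therefore have a common zero, which we take as origin. If some linear part has a non-zero scalar component, then $W_0=0$.

Now put the skew parts simultaneously in block diagonal form. Then $\mathcal K$ lies in the span of at most $n$ fields $E_i$. These are unit rotations in mutually orthogonal planes of $W_0^\perp$, together with either orthonormal translations along $W_0$ or the dilation.

The $E_i$ are pointwise orthogonal on $\mathbb H$, and $\operatorname{tr}E_iE_j=0$ for $i\ne j$. By (2.1), they are orthogonal for every norm $\|\cdot\|_{x'}$. Hence
$$\rho(x')\le\rho(x)\max_i\frac{\|E_i\|_x}{\|E_i\|_{x'}},\qquad x'\in S(x,R).$$
For a translation, $\|E_i\|^2=2/y^2$. For a rotation or the dilation, $\|E_i\|^2=\cosh 2d(\cdot,\Pi)$, where $\Pi$ is the fixed subspace or the axis. This proves the first claim.

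If $n=2$, either all $E_i$ are translations, or they all have the same geodesic $\Pi$. The model function of the geodesic with endpoints $\xi,\xi'$ is $(\eta_\xi\eta_{\xi'})^{1/2}$. ∎

Put $\kappa=3/2$ if $n\ge3$ and $\kappa=1$ if $n=2$. Put $\alpha(s)=\min(s,2\kappa-s)$.

**Lemma 2.2.** *Let $0<s<2\kappa$ with $s\neq\kappa$. Every model function $m$ at $x$ satisfies $A_Rm^s(x)\le C_se^{-\alpha(s)R}$. Consequently*
$$A_R\rho^s(x)\le C_se^{-\alpha(s)R}\rho(x)^s+C_se^{3sR},$$
*and the last term may be omitted if $\rho(x)>e^{2R}/\epsilon_0$.*

*Proof.* We may assume $R\ge1$. Parametrize $S(x,R)$ by unit vectors $\theta\in S^n$, and put $Z=e^{-R}/m$. Then $Z\ge e^{-2R}$. We claim that $\{Z\le\delta\}$ has measure at most $C\delta^\kappa$ for $\delta\le1$.

If $m=\eta_\xi$, then $1/m=\cosh R-\theta_1\sinh R$ in suitable coordinates. So $Z\le\delta$ implies $1-\theta_1\le C\delta$, a condition of measure at most $C\delta^{n/2}$. This also settles the case $n=2$, because $(\eta_\xi\eta_{\xi'})^{1/2}\le\max(\eta_\xi,\eta_{\xi'})$.

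Let $n\ge3$, let $m$ come from a subspace $\Pi$, and put $r=d(x,\Pi)$. In suitable coordinates, the hyperboloid model gives
$$\sinh^2d(\cdot,\Pi)\ge(\cosh R\sinh r-\theta_1\sinh R\cosh r)^2+\theta_2^2\sinh^2R .$$
Thus $Z\le\delta$ implies
$$|\theta_1-\coth R\tanh r|\le C\delta,\qquad|\theta_2|\le C\delta\cosh r .$$
The first inequality also gives $\theta_2^2\le2(1-\theta_1)\le2\cosh^{-2}r+C\delta$. The two bounds on $\theta_2$ together imply $|\theta_2|\le C\sqrt\delta$. So $(\theta_1,\theta_2)$ lies in a rectangle of area $C\delta^{3/2}$. For $n\ge3$, the pair $(\theta_1,\theta_2)$ has a bounded density. This proves the claim.

Integrating gives $A_Rm^s(x)\le C_se^{-sR}(1+e^{2R(s-\kappa)})$, which is the first assertion. If $\rho(x)>e^{2R}/\epsilon_0$, apply Lemma 2.1. Otherwise $\rho\le e^{3R}/\epsilon_0$ on $S(x,R)$. ∎

**Lemma 2.3.** *There is $R\ge1$ with the following property. For every $x$ with $\rho(x)>e^{2R}/\epsilon_0$, there is a positive measure on $S(x,R)$, written $f\mapsto\mathcal Tf(x)$, such that:*

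1. *$|\nabla v|(x)\le\mathcal T|\nabla v|(x)$ for every $v$ harmonic on $B(x,R+1)$;*
2. *$\mathcal T\rho^\beta(x)\le\frac12\rho(x)^\beta$.*

*If $n\ge3$, we may take $\mathcal T=e^RA_R$, and at these points we also have*
$$\mathcal T\rho^{3\beta/2}\le\tfrac12\rho^{3\beta/2},\qquad\mathcal T\rho^{7/5}\le\tfrac12e^{-R/3}\rho^{7/5}.\tag{2.2}$$

*Proof.* For any Killing field $K$, the function $Kv$ is harmonic. So $|Kv|(x)\le A_R(|K||\nabla v|)(x)$.

If $n\ge3$, take for $K$ the unit translation along the geodesic through $x$ in the direction of $\nabla v(x)$. Then $|K|\le\cosh R$ on $S(x,R)$, which gives (1). The other inequalities follow from Lemma 2.2 for large $R$, because $\alpha(\beta)>1$, $\alpha(3\beta/2)>1$ and $\alpha(7/5)>4/3$.

If $n=2$, take $\xi,\xi'$ from Lemma 2.1, and use coordinates with $\xi=\infty$ and $x=(0,1)$. Every unit vector at $x$ is the value of a field
$$K=a\cdot\partial_z+b(z\cdot\partial_z+y\partial_y),\qquad|a|^2+b^2=1.$$
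On $S(x,R)$ we have $|K|^2\le(1+|z|^2+y^2)/y^2=2\cosh R/y$. So (1) holds with $\mathcal Tf=2e^{R/2}A_R(\eta_\xi^{-1/2}f)$. By Lemmas 2.1 and 2.2,
$$\frac{\mathcal T\rho^\beta(x)}{\rho(x)^\beta}\le Ce^{R/2}A_R\big(\eta_\xi^{\beta-1/2}+\eta_{\xi'}^{\beta-1/2}\big)(x)\le Ce^{(1-\beta)R}.$$
This gives (2) for large $R$. ∎

From now on, $R$ is fixed as in Lemma 2.3.

**Lemma 2.4.** *(a) For $0<s<2\kappa$, we have $\sup_t\mathbb E_o\,\rho(X_t)^s<\infty$.*

*(b) If $n\ge3$, there is $C_1$ such that for all $T\ge1$,*
$$\mathbb P_o\Big(\int_0^T\min\big(\rho(X_t)^{2\beta},T^{1/3}\big)\,dt>C_1T\Big)\le CT^{-2}.$$

*Proof.* (a) Since $\rho\ge1$, we may assume $s\ne\kappa$. The heat kernel is radial. The distance $d(X_0,X_t)$ has all exponential moments and tends to infinity. Averaging Lemma 2.2 over the radius therefore gives $t_0$ and $B$ such that
$$\mathbb E_x\rho(X_{t_0})^s\le\tfrac12\rho(x)^s+B\quad\text{for all }x.\tag{2.3}$$
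Also $\mathbb E_x\rho(X_t)^s\le C\rho(x)^s$ for $t\le t_0$. Iteration proves (a).

(b) Use (2.3) with $s=2\beta$, and put $\Theta=T^{1/3}$. Let $\Phi(w)=w$ for $w\le\Theta$, and $\Phi(w)=\Theta+\Theta\log(w/\Theta)$ for $w\ge\Theta$. This function is increasing, concave and $1$-Lipschitz. It satisfies $\Phi(w)-\Phi(w/2)\ge\frac12\min(w,\Theta)$.

Put $Z_j=\rho(X_{jt_0})^{2\beta}$, and let $I_j$ be the integral in (b) taken over $[jt_0,(j+1)t_0]$. Write $\mathbb E_j$ for conditional expectation at time $jt_0$. Jensen's inequality gives
$$\mathbb E_j\Phi(Z_{j+1})\le\Phi(Z_j)-\tfrac12\min(Z_j,\Theta)+B,\qquad\mathbb E_jI_j\le C_0\min(Z_j,\Theta).$$
Hence $Y_j=I_j+2C_0\big(\Phi(Z_{j+1})-\Phi(Z_j)\big)$ satisfies $\mathbb E_jY_j\le2C_0B$. Since $w\Phi'(w)\le\Theta$,
$$|Y_j|\le C\Theta\big(1+d(X_{jt_0},X_{(j+1)t_0})\big).$$

Let $m=\lceil T/t_0\rceil$. By Burkholder's inequality, $\sum_{j<m}(Y_j-\mathbb E_jY_j)$ has $L^{12}$ norm at most $C\Theta\sqrt T=CT^{5/6}$. So it exceeds $T$ with probability at most $CT^{-2}$. Finally, $\sum_{j<m}I_j\le\sum_{j<m}Y_j+2C_0Z_0$. ∎

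## 3. A positive solution with finite flux

In Sections 3–5, $\Gamma$ satisfies the hypotheses of Theorem A or Theorem C. We assume that $\Lambda_{nc}$ has Lebesgue measure zero, since otherwise both theorems are trivial.

### Killed Brownian motion

Fix a smooth invariant function $V\ge0$, not identically zero, supported in $\Gamma B(o,1)$. Put
$$e_t=\exp\Big(-\int_0^tV(X_s)\,ds\Big),\qquad Gf(x)=\mathbb E_x\int_0^\infty e_tf(X_t)\,dt.$$
The kernel $G(x,x')$ is the Green function of $\Delta-V$ on $\mathbb H$. The function $q=GV\in(0,1]$ is the probability that Brownian motion, killed at rate $V$, is eventually killed.

For invariant $f,f'\ge0$, symmetry gives $\int_Mf\,Gf'=\int_Mf'\,Gf$. If $f$ is bounded with compact support in $M$, then $Gf$ is bounded. This follows from the strong Markov property, because $\mathbb E_xe_1\le1-c$ on the support of $f$.

If $f\ge0$ is invariant and vanishes on $B(o,2)$, Harnack's inequality gives
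$$Gf(o)\asymp\int_MV\,Gf=\int_Mfq\le\int_Mf.\tag{3.1}$$

### Approximating functions

A group is geometrically finite exactly when the thick part of its convex core is compact [Bo]. So there are points $x_k$ in the convex hull of $\Lambda$ that tend to infinity in $M$ and have injectivity radius bounded below. We may assume $d(x_k,\Gamma o)\ge5$.

Choose smooth invariant functions $h_k\ge0$, supported in $\Gamma B(x_k,1)$, with $h_k\le C$ and $\int_Mh_k=1$. Put $u_k=Gh_k$, so that $\Delta u_k=Vu_k-h_k$. By (3.1) and Harnack's inequality, $u_k\le C$ on $B(o,1)$. Hence $|\Delta u_k|\le C$ everywhere. Constants in this section do not depend on $k$.

Put $\mathcal D=\{\rho>\rho_0\}$. Here $\rho_0\ge e^{2R}/\epsilon_0$ is chosen so large that the $(R+1)$-neighbourhood of $\mathcal D$ misses the supports of $V$ and of all the $h_k$.

**Lemma 3.1.** *For $0\le a<b$,*
$$\int_{M\cap\{a<u_k<b\}}|\nabla u_k|^2\le b-a.\tag{3.2}$$
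*Moreover, $|\nabla u_k|\le C\rho^\beta$ and $u_k\le Ce^{\beta d(\cdot,\Gamma o)}$.*

*Proof.* For $\lambda>0$, let $v_\lambda=(\lambda+V-\Delta)^{-1}h_k\in H^1(M)$. Testing its equation against $\min((v_\lambda-a)_+,b-a)$ gives (3.2) for $v_\lambda$. As $\lambda\downarrow0$, the functions $v_\lambda$ increase to $u_k$ and converge in $C^1_{loc}$. Fatou's lemma gives (3.2).

Put $g_k=|\nabla u_k|$, and let $x\notin\mathcal D$. Choose $x'\in B(x,1)$ maximizing $(1-d(x,x'))^{n+1}g_k(x')$, and put $\delta=1-d(x,x')$. On $B'=B(x',\delta/2)$ we have $g_k\le2^{n+1}g_k(x')$. So $u_k$ oscillates by at most $C\delta g_k(x')$ on $B'$.

By (3.2) and the multiplicity bound, $\int_{B'}g_k^2\le C\delta g_k(x')$. The interior gradient estimate now gives
$$g_k(x')\le C\Big(\delta^{-n-1}\int_{B'}g_k^2\Big)^{1/2}+C\|\Delta u_k\|_\infty\le C\big(\delta^{-n}g_k(x')\big)^{1/2}+C.$$
Thus $g_k(x')\le C\delta^{-n}$, and so $g_k(x)\le C$.

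The number $S=\sup g_k/\rho^\beta$ is finite, because $u_k$ and $\Delta u_k$ are bounded. On $\mathcal D$, Lemma 2.3 gives $g_k\le\mathcal Tg_k\le\frac S2\rho^\beta$. Hence $S\le\max(C,S/2)$, so $S\le C$. Integrating along a shortest geodesic from $\Gamma o$ gives the last bound. ∎

The next lemma is the only place where conformal finiteness is used.

**Lemma 3.2.** $\liminf_k u_k(o)>0$.

*Proof.* By (3.1), we must bound $\int_Mh_kq$ from below. If Brownian motion on $M$ is recurrent, then $q\equiv1$ and we are done. Otherwise the conical limit set has Lebesgue measure zero [Su1]. Then $\Lambda$ is null, and $X_t$ converges almost surely to a point of $\Omega$.

We choose finitely many open sets $W\subset\mathbb H\cup\Omega$ as follows.

* For a standard cusp $\{\operatorname{dist}(z,F)\ge r\}$, take $W=\{\operatorname{dist}(z,F)^2+y^2>4r^2\}$.
* For a one-sided cusp, written as $\{z_1\ge0\}$, take $W=\{z_1>1+2y\}$.
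* The rest of $\Omega/\Gamma$ is compact. Cover it by hyperbolic half-spaces $W$ whose closed ideal balls lie in $\Omega$.

The images of these sets form an open neighbourhood $O$ of $\Omega/\Gamma$ in $\overline M=(\mathbb H\cup\Omega)/\Gamma$.

*The support of $h_k$ misses $O$ for large $k$.* Consider a point of the convex hull within distance $1$ of some $W$. For the second type there is no such point, because the hull lies in $\{z_1\le0\}$. For the third type, such points form a bounded set. For the first type, the point satisfies $\operatorname{dist}(z,F)\le r$ and $y\ge c$. A lower bound on its injectivity radius also forces $y\le C$, so it lies in a fixed compact set modulo $\Gamma_\infty$. Since $x_k\to\infty$ in $M$, the assertion follows.

*The frontier of $O$.* This frontier lies in the closure of the images of the frontiers of the sets $W$. For the first and third types, these images are compact in $\overline M$. For the second type, the part $y\le2^m$ has compact image. A compact subset of $\overline M$ disjoint from $O$ is a compact subset of $M$.

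So for each $m$, the frontier of $O$ lies in $K_m\cup\overline{\Sigma_m}$. Here $K_m\subset M$ is compact, and $\Sigma_m$ is the union of the images of the sets $\{z_1=1+2y,\ y\ge2^m\}$. Under the hypotheses of Theorem C, $\Sigma_m$ is empty.

*The set $\Sigma_m$ is rarely reached.* Let $n\ge3$, and let $f_m$ be the indicator of the $1$-neighbourhood of $\Sigma_m$. Then $Gf_m\ge c$ on $\overline{\Sigma_m}$, with $c$ independent of $m$. So the killed process on $M$, started with density $h_k$, reaches $\overline{\Sigma_m}$ with probability at most
$$C\int_Mh_k\,Gf_m=C\int_Mf_mu_k.$$
The neighbourhood of the part $2^j\le y\le2^{j+1}$ has volume at most $C2^{j(1-n)}$ in $M$. It lies within distance $j\log2+C$ of $\Gamma o$. By Lemma 3.1, the probability is at most $C\sum_{j\ge m}2^{j(\beta+1-n)}$. Fix $m$ so that this is below $1/2$.

Before killing, the path almost surely meets the frontier of $O$. So with probability at least $1/2$, the killed process is either killed or reaches $K_m$. Therefore $\int_Mh_kq\ge\frac12\min_{K_m}q>0$. ∎

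### A barrier

For $\xi\in S^n$ and small $r$, let $D(\xi,r)$ be the half-space with ideal boundary the ball $B(\xi,r)$. Let $w$ be the Poisson integral of the function equal to $(\operatorname{dist}(\cdot,\xi)/r-1)^{-1/2}$ on the annulus $r<\operatorname{dist}(\cdot,\xi)<2r$, and zero elsewhere. Then
$$w(o)\le Cr^n,\qquad\lim_{x\to\xi}w(x)=0,\qquad w\ge c\big(re^{d(o,\cdot)}\big)^{1/2}\ge c'\ \text{ on }\partial D(\xi,r).\tag{3.3}$$
For the last bound, take $x\in\partial D(\xi,r)$ at Euclidean distance $t\asymp e^{-d(o,x)}$ from $S^n$. Then $t\le Cr$. The annulus contains a ball of radius $ct$ within distance $Ct$ of $x$, and the boundary function is at least $c(r/t)^{1/2}$ on that ball.

**Proposition 3.3.** *There is a positive invariant solution of $\Delta u=Vu$ with $u(o)=1$ such that $g=|\nabla u|$ satisfies*
$$g\le Cu,\qquad g\le C\rho^\beta,\qquad\int_{M\cap\{u<a\}}g^2\le Ca\quad(a>0).\tag{3.4}$$
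*Moreover, $u$ tends to $0$ at every point of $\Omega$.*

*Proof.* By (3.1), Lemma 3.2 and Harnack's inequality, a subsequence of $u_k/u_k(o)$ converges in $C^1_{loc}$ to a positive solution $u$. The first bound in (3.4) follows from Harnack's inequality and the interior gradient estimate. The other two follow from Lemma 3.1.

Let $\xi\in\Omega$. Choose $r$ so small that $\rho$ is bounded on $D=D(\xi,r)$, and $D$ misses both the support of $V$ and the $1$-neighbourhood of the convex hull. By Lemma 3.1, $u_k\le C(1+d(o,\cdot))$ on $\overline D$. So $u_k\le Cw$ on $\partial D$, where $C$ may now depend on $D$.

Let $\sigma$ be the exit time from $D$. Since $h_k$ vanishes on $D$, for $x\in D$ we have
$$u_k(x)=\mathbb E_x[u_k(X_\sigma);\sigma<\infty]\le Cw(x).$$
Hence $u\le Cw$ on $D$, and $u\to0$ at $\xi$. ∎

## 4. The gradient deep in the thin part

For the sharp gauge, we supplement the pointwise bound $g\le C\rho^\beta$ with a weighted energy estimate.

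**Lemma 4.1.** *Let $n\ge3$. For every $b\ge1$ there is an invariant function $F_b\ge0$ such that*
$$g\le F_b+Cb^{-1/2}\rho^{3\beta/2}\ \text{ on }\{u\le b\},\qquad\int_MF_b^2\,\rho^{2/3}\le Cb.$$

*Proof.* Put $\chi=\min(1,(2-u/b)_+)$ and $f=\chi g$. Let $x\in\mathcal D$ and $x'\in S(x,R)$. By (3.4), $g(x')\le C\rho(x)^\beta$ and
$$|\chi(x)-\chi(x')|\le\min\big(1,C\rho(x)^\beta/b\big)\le Cb^{-1/2}\rho(x)^{\beta/2}.$$
Put $\mathcal S=1_{\mathcal D}\,e^RA_R$ and $f_0=f1_{M\setminus\mathcal D}$. Since $g\le\mathcal Sg$ on $\mathcal D$, we obtain, everywhere,
$$f\le f_0+Cb^{-1/2}\rho^{3\beta/2}+\mathcal Sf .$$

Iterate this inequality. By Lemma 2.3, $\mathcal S^jf\le C2^{-j}\rho^\beta\to0$ and $\mathcal S^j\rho^{3\beta/2}\le2^{-j}\rho^{3\beta/2}$. The pointwise bound follows with $F_b=\sum_{j\ge0}\mathcal S^jf_0$.

By (3.4), $\|f_0\|_{L^2(M)}^2\le Cb$. The operator $A_R$ is a symmetric, positivity-preserving contraction of $L^2(M)$. Schur's test with the function $\rho^{7/5}$ and (2.2) show that $\mathcal S1_{\mathcal D}$ has norm at most $\frac12e^{-R/3}$.

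For $j\ge1$ we have $\mathcal S^jf_0=(\mathcal S1_{\mathcal D})^{j-1}\mathcal Sf_0$. This function is supported where $\rho\le\rho_0e^{jR}$. Therefore $\|\rho^{1/3}\mathcal S^jf_0\|_2\le C2^{-j}\sqrt b$ for all $j\ge0$. Summing over $j$ completes the proof. ∎

## 5. Proofs of Theorems A and C

Let $\mathbb Q$ be the law of the diffusion started at $o$ with generator $\Delta+2\nabla\log u\cdot\nabla$. Its drift is bounded, so it does not explode. It is the Doob transform by $u$ of the killed process. Thus, for a stopping time $\sigma$ and an event $E$ determined by time $\sigma$,
$$\mathbb Q(E,\ \sigma<\infty)=\mathbb E_o[e_\sigma u(X_\sigma);E,\ \sigma<\infty].\tag{5.1}$$
Put
$$U_t=u(X_t),\qquad J_t=\int_0^tg(X_s)^2\,ds.$$

**Lemma 5.1.** *The following hold $\mathbb Q$-almost surely.*

*(a) $d(o,X_t)\ge ct$ for large $t$, and $X_t$ converges to a point $X_\infty\in S^n$.*

*(b) $X_\infty\in\Lambda_{nc}$.*

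*(c) $\sup_tU_t/\psi(J_t)<\infty$.*

*Proof.* (a) Use coordinates with $o=(0,1)$. Under $\mathbb P_o$, we have $d(o,X_t)\ge-\log y(X_t)=nt+\sqrt2B_t$, where $B$ is a standard Brownian motion. So for $c\le n/2$, the path visits $\overline B(o,cm)$ after time $m$ with probability at most $e^{-c_1m}$, where $c_1=c_1(n)>0$.

Since $u\le e^{Cd(o,\cdot)}$, (5.1) bounds the $\mathbb Q$-probability of this event by $e^{(Cc-c_1)m}$. This is summable for small $c$, which gives linear escape. Since the drift is bounded, the hyperbolic diameter of $X[m,m+1]$ is almost surely $o(m)$. The Euclidean diameters of these pieces therefore decay exponentially, and the path converges.

(b) The process $1/U_t$ is a positive $\mathbb Q$-supermartingale, so $U_t$ does not tend to $0$. By Proposition 3.3, $X_\infty\notin\Omega$.

To exclude conical points we use Ancona's inequality [An]. It applies because $V$ is bounded and $-\Delta+V\ge n^2/4$ on $\mathbb H$. Combined with Harnack's inequality, it says that for every $\ell\ge1$,
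$$G(x_1,x_3)\le C_\ell\,G(x_1,x_2)\,G(x_2,x_3)$$
whenever $x_2$ is within distance $\ell$ of $[x_1,x_3]$ and at distance more than $\ell+1$ from both endpoints.

Fix $\ell$, and let $\gamma\in\Gamma$ satisfy $d(o,\gamma o)>\ell+1$. Let $\mathcal C_\gamma$ be the open set of points $x$ such that $d(x,\gamma o)>\ell+1$ and $[o,x]$ meets $B(\gamma o,\ell)$.

Let $\sigma$ be the hitting time of a compact set $Z\subset\mathcal C_\gamma$. The reduced function $x\mapsto\mathbb E_x[e_\sigma u(X_\sigma);\sigma<\infty]$ is at most $u$. Off $Z$, it is the Green potential of a measure on $Z$. Ancona's inequality and (5.1) therefore give
$$\mathbb Q(\sigma<\infty)\le C_\ell\,G(o,\gamma o)\,u(\gamma o)=C_\ell\,G(o,\gamma o).$$
By exhaustion, the same bound holds for the probability of entering $\mathcal C_\gamma$.

The sum $\sum_{\gamma\ne1}G(o,\gamma o)$ is finite, by Harnack's inequality and $GV\le1$. So almost surely the path enters only finitely many $\mathcal C_\gamma$. If the ray $[o,X_\infty)$ meets $B(\gamma o,\ell)$, the path does enter $\mathcal C_\gamma$. Since this holds for every integer $\ell$, the point $X_\infty$ is not conical.

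(c) By Itô's formula,
$$U_t=1+N_t+\int_0^t\frac{2\,dJ_s}{U_s}+\int_0^t(Vu)(X_s)\,ds,$$
where $N$ is a continuous local martingale with $\langle N\rangle=2J$. The integral $I=\int_0^\infty(Vu)(X_s)\,ds$ has $\mathbb Q$-expectation $G(Vu^2)(o)<\infty$.

For $b\ge1$, consider the last time before $t$ at which $U\le b$. This gives
$$U_t\le b+2\sup_{s\le t}|N_s|+2J_t/b+I.$$
Take $b=1+\sqrt{J_t}$. Since $N$ is a time-changed Brownian motion, the law of the iterated logarithm gives $\sup_{s\le t}|N_s|=O(\psi(J_t))$. This proves (c). ∎

Put $\Psi=\psi$ if $n\ge3$, and $\Psi(t)=(1+t)^p$ if $n=2$.

**Proposition 5.2.** *$\mathbb Q$-almost surely, $U_t=O(\Psi(t))$.*

*Proof.* Let $a$ run through the large powers of $2$, and let $\tau$ be the first time at which $U=a$. Up to time $\tau$, the density in (5.1) is at most $a$, and $g(X_t)\le Ca$.

*The case $n\ge3$.* Put
$$T=a^{1.95},\qquad b=a^{1.1},\qquad L=a^{0.3}.$$
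Note that $L^{2\beta}\le T^{1/3}$. Use (3.4) where $\rho\le L$, and Lemma 4.1 where $\rho>L$. On $\{u\le a\}$ this gives
$$g^2\le C\Big[\min(\rho^{2\beta},T^{1/3})+F_b^21_{\{\rho>L\}}+a^{0.05}\big(b^{-1/2}\rho^{3\beta/2}\big)^{1.95}\Big].$$
Let $I_1,I_2,I_3$ be the integrals of the three terms in brackets along the path over $[0,T\wedge\tau]$.

By Lemma 2.4(b),
$$\mathbb Q(I_1>C_1T)\le CaT^{-2}.$$
For large $a$, the set $\{\rho>L\}$ misses $B(o,2)$. By (5.1), (3.1) and Lemma 4.1,
$$\mathbb E_{\mathbb Q}I_2\le a\,G\big(F_b^21_{\{\rho>L\}}\big)(o)\le CabL^{-2/3}=Ca^{-0.05}\,T .$$
Since $1.95\cdot3\beta/2<3$, Lemma 2.4(a) gives
$$\mathbb E_{\mathbb Q}I_3\le Ca^{1.05}b^{-0.975}\,T=Ca^{-0.0225}\,T .$$

By Markov's inequality and the Borel–Cantelli lemma, almost surely $J_{T\wedge\tau}\le CT$ for all large $a$. If $\tau\le T$, Lemma 5.1(c) then gives $a=U_\tau=O(\psi(a^{1.95}))$, which is false for large $a$. So $\tau>T$ and $J_T\le CT$ for all large $a$.

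The times $T$ form a geometric sequence, so $J_t=O(t)$. Lemma 5.1(c) now gives $U_t=O(\psi(t))$.

*The case $n=2$.* Put $T=a^{1-3\epsilon}=a^{1/p}$. On $\{u\le a\}$ we have $g^2\le Ca^\epsilon\rho^{\beta(2-\epsilon)}$, and $\beta(2-\epsilon)<2$. By Lemma 2.4(a),
$$\mathbb E_{\mathbb Q}J_{T\wedge\tau}\le Ca^{1+\epsilon}T=Ca^{2-2\epsilon}.$$
So almost surely $J_{T\wedge\tau}\le a^{2-\epsilon}$ for all large $a$. As before, Lemma 5.1(c) forces $\tau>T=a^{1/p}$. Hence $U_t=O(t^p)$. ∎

**Proof of Theorems A and C.** By Proposition 5.2 and Lemma 5.1(a), there is a constant $C_2$ such that the event
$$E=\{U_t\le C_2\Psi(d(o,X_t))\text{ for all }t\}$$
has positive probability. Define $\nu(\cdot)=\mathbb Q(E,\ X_\infty\in\cdot)$. This is a non-zero measure, and it is carried by $\Lambda_{nc}$ by Lemma 5.1(b).

Let $\xi\in S^n$ and let $r$ be small. A path converging to a point of the open ball $B(\xi,r)$ hits $\partial D(\xi,r)$. Let $\sigma$ be the hitting time.

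The function $\Psi$ is non-decreasing and satisfies $\Psi(t+s)\le C\Psi(t)e^{s/2}$ for $s,t\ge0$. So by (3.3), $\Psi(d(o,\cdot))\le C\Psi(\log\frac1r)\,w$ on $\partial D(\xi,r)$. Using (5.1) and the harmonicity of $w$, we get
$$\begin{aligned}\nu(B(\xi,r))&\le\mathbb Q\big(\sigma<\infty,\ U_\sigma\le C_2\Psi(d(o,X_\sigma))\big)\\&\le C_2\,\mathbb E_o\big[\Psi(d(o,X_\sigma));\sigma<\infty\big]\\&\le C\,\Psi(\log\tfrac1r)\,w(o)\ \le\ Cr^n\,\Psi(\log\tfrac1r).\end{aligned}$$
The mass distribution principle completes the proof. ∎

## 6. Proof of Theorem B

### The group

By Millson [Mi], there is a closed hyperbolic $(n+1)$-manifold containing a connected, embedded, two-sided, non-separating, totally geodesic hypersurface $S$. Cut the dual infinite cyclic cover along one lift of $S$, and let $M_+$ be one of the two halves.

The universal cover of $M_+$ is a convex set $\mathcal C\subset\mathbb H$ bounded by disjoint hyperplanes. Let $\Gamma=\pi_1(M_+)$, and take $o\in\mathcal C$. Then $M$ is $M_+$ with a funnel $S\times[0,\infty)$ attached.

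By periodicity, the injectivity radius is bounded above and below on $M_+$. The upper bound shows that no ideal point of $\mathcal C$ lies in $\Omega$. So $\Lambda$ is the ideal boundary of $\mathcal C$, the convex core is $M_+$, and $\Omega/\Gamma\cong S$. The lower bound shows that $\Gamma$ is geometrically infinite.

Theorem A gives $\mathcal H^\varphi(\Lambda)>0$. It remains to show that this measure is finite.

### A harmonic function

Integrating the harmonic $1$-form dual to $S$ gives a harmonic function $f$ on the cyclic cover. We normalize it to increase by $1$ under the deck generator that moves into $M_+$.

Let $\chi$ be a smooth function on $M$ that vanishes near the closed funnel and equals $1$ on $M_+$ outside a compact set. Let $G_M$ be the Green operator of $-\Delta$ on $M$, which exists because $M$ has a funnel. Put
$$v=\chi f+G_M\Delta(\chi f).$$
The second term is the potential of a compactly supported function. So it is bounded and tends to $0$ in the funnel. Thus $v$ is harmonic, tends to $0$ in the funnel, and equals $f+O(1)$ on $M_+$. By the minimum principle, $v>0$. Rescale it so that $v(o)=1$.

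Interior estimates show that the gradient and Hessian of $v$ are bounded. For some $R_0$, the function $v$ oscillates by at least $1$ on $B(x,R_0)$ for every $x\in\mathcal C$. Hence:

$(*)$ *Within distance $R_0$ of each point of $\mathcal C$, there is a ball of radius $c$ on which $|\nabla v|\ge c$.*

**Lemma 6.1.** *There is $\epsilon_1>0$ with the following property. No probability measure $\nu$ on $\Lambda$ has a Poisson integral $h$ satisfying $h\le\epsilon_1\psi(d(o,\cdot))$ outside a compact subset of $\mathbb H$.*

*Proof.* Suppose that $\nu$ is such a measure. Its Poisson integral has $h(o)=1$. Let $\mathbb Q^h$ and $\mathbb Q^v$ be the Doob transforms of $\mathbb P_o$ by $h$ and $v$. In this proof, put $J_t=2\int_0^t|\nabla v|^2(X_s)\,ds$, so that $J_t\le Ct$.

*Step 1. There are constants $c_0,C_0$, independent of $\nu$, such that $\mathbb Q^h$-almost surely $d(o,X_t)\le C_0t$ and $J_t\ge c_0t$ for all large $t$.*

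The law $\mathbb Q^h$ is a mixture of the laws corresponding to point masses. So we may assume $\nu=\delta_\xi$ with $\xi\in\Lambda$. Take coordinates with $\xi=\infty$ and $o=(0,1)$. Then $h=y^n$, and $X=(Z,Y)$ satisfies
$$\log Y_t=nt+\sqrt2B_t,\qquad dZ_t=\sqrt2\,Y_t\,dB'_t,$$
with independent Brownian motions $B$ and $B'$. The maximal displacements over successive unit time intervals are i.i.d. and integrable. This gives the bound on the distance.

At integer times, $\zeta_j=Z_j/Y_j$ satisfies a recursion $\zeta_{j+1}=a_j\zeta_j+b_j$. The pairs $(a_j,b_j)$ are i.i.d., with $\mathbb E\log a_j=-n$ and $\mathbb E|b_j|<\infty$. Therefore $\zeta_j$ differs by $o(1)$ from a stationary ergodic sequence whose law depends only on $n$.

So for some $R_1=R_1(n)$, the point $X_j$ is within distance $R_1$ of the ray $[o,\xi)\subset\mathcal C$ for a set of $j$ of lower density at least $1/2$. For each such $j$, $(*)$ and the boundedness of the drift show that $J_{j+1}-J_j\ge c$ with conditional probability at least $c$. The strong law for bounded martingale differences completes Step 1.

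*Step 2. A lower bound for a probability.* Under $\mathbb Q^h$, the process $(v/h)(X_t)$ is a positive martingale starting at $1$. So with probability at least $1/2$, it never exceeds $2$.

Let $\sigma_j$ be the first time at which $J=2^j$. Then $\sigma_j\ge c2^j$, and by Step 1, almost surely $\sigma_j\le2^j/c_0$ for large $j$. Consequently there are an index $j_0$ and a constant $C_3$, the latter independent of $\nu$ and $\epsilon_1$, such that the events
$$E_m=\big\{\sigma_m<\infty,\ \ v(X_{\sigma_j})\le2h(X_{\sigma_j})\le C_3\epsilon_1\psi(2^j)\ \text{ for }j_0\le j\le m\big\}$$
satisfy $\mathbb Q^h(E_m)\ge1/4$ for all $m\ge j_0$.

*Step 3. An upper bound for the same probability.* By Itô's formula, under $\mathbb Q^v$ the process $v(X_t)$, run with the clock $J$, is a three-dimensional Bessel process. If the clock is bounded, we continue this process independently. It has the law of $|\mathbf B_s|$, where $\mathbf B$ is a Brownian motion in $\mathbb R^3$ with $|\mathbf B_0|=1$. In particular, $\mathbb E|\mathbf B_s|^{-2}\le C/s$.

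The inequalities $|\mathbf B_{2^j}|\le C_3\epsilon_1\psi(2^j)$ for $j_0\le j\le m$ imply
$$2^{-j/2}\,|\mathbf B_{2^{j+1}}-\mathbf B_{2^j}|\le CC_3\epsilon_1\sqrt{\log j}\qquad(j_0\le j<m).$$
These events are independent. If $\epsilon_1$ is small, each has probability at most $1-j^{-1/2}$ for large $j$. So $\mathbb Q^v(E_m)=O(e^{-\sqrt m})$. By the Cauchy–Schwarz inequality,
$$\mathbb Q^h(E_m)=\mathbb E_{\mathbb Q^v}\Big[\frac hv(X_{\sigma_m});E_m\Big]\le C\psi(2^m)\,2^{-m/2}\,\mathbb Q^v(E_m)^{1/2}=O\big(\sqrt{\log m}\;e^{-\sqrt m/2}\big).$$
This tends to zero, contradicting Step 2. ∎

### Conclusion

Suppose that $\mathcal H^\varphi(\Lambda)=\infty$, and let $\epsilon'>0$. Apply Frostman's construction to dyadic cubes of diameter at most $\delta$, and normalize the resulting measure. For small $\delta$, this gives a probability measure $\nu$ on $\Lambda$ with $\nu(B(\xi,r))\le\epsilon'\varphi(r)$ for all $\xi$ and all $r\le\delta$.

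Let $x$ be at Euclidean distance $r$ from $S^n$, and let $\xi$ be its radial projection. The Poisson integral $h$ of $\nu$ satisfies
$$h(x)\le Cr^{-n}\sum_{j\ge0}2^{-2nj}\,\nu(B(\xi,2^jr))\le C\epsilon'\psi(d(o,x))+Cr^n\delta^{-2n}.$$
For small $\epsilon'$, this contradicts Lemma 6.1. Hence $\mathcal H^\varphi(\Lambda)<\infty$. ∎

## References

[An] A. Ancona, Negatively curved manifolds, elliptic operators, and the Martin boundary, *Ann. of Math.* 125 (1987).

[BJ1] C. Bishop and P. Jones, Hausdorff dimension and Kleinian groups, *Acta Math.* 179 (1997).

[BJ2] C. Bishop and P. Jones, The law of the iterated logarithm for Kleinian groups, in *Lipa's Legacy*, Contemp. Math. 211 (1997).

[Bo] B. Bowditch, Geometrical finiteness for hyperbolic groups, *J. Funct. Anal.* 113 (1993).

[CQY] S.-Y. A. Chang, J. Qing and P. Yang, On finiteness of Kleinian groups in general dimension, *J. Reine Angew. Math.* 571 (2004); arXiv:math/0305083.

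[EM] A. Eskin and G. Margulis, Recurrence properties of random walks on finite volume homogeneous manifolds, in *Random Walks and Geometry*, de Gruyter, 2004.

[FM] J. L. Fernández and M. V. Melián, Escaping geodesics of Riemannian surfaces, *Acta Math.* 187 (2001).

[GLM] T. Gelander, A. Levit and G. Margulis, Effective discreteness radius of stabilizers for stationary actions, *Michigan Math. J.* 72 (2022).

[Go] Z. Gönye, Dimension of escaping geodesics, *Trans. Amer. Math. Soc.* 360 (2008).

[KL1] M. Kapovich and B. Liu, Geometric finiteness in negatively pinched Hadamard manifolds, *Ann. Acad. Sci. Fenn. Math.* 44 (2019).

[KL2] M. Kapovich and B. Liu, Hausdorff dimension of non-conical limit sets, *Trans. Amer. Math. Soc.* 373 (2020).

[Ma] N. Makarov, Probability methods in the theory of conformal mappings, *Leningrad Math. J.* 1 (1990).

[Mi] J. Millson, On the first Betti number of a constant negatively curved manifold, *Ann. of Math.* 104 (1976).

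[MY] M. Mj and W. Yang, Hausdorff dimension of non-conical and Myrberg limit sets, arXiv:2506.04955.

[Ra] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[Su1] D. Sullivan, The density at infinity of a discrete group of hyperbolic motions, *Publ. Math. IHÉS* 50 (1979).

[Su2] D. Sullivan, Growth of positive harmonic functions and Kleinian group limit sets of zero planar measure and Hausdorff dimension two, in *Geometry Symposium, Utrecht 1980*, Lecture Notes in Math. 894 (1981).

[Su3] D. Sullivan, Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups, *Acta Math.* 153 (1984).

[Tu] P. Tukia, The Hausdorff dimension of the limit set of a geometrically finite Kleinian group, *Acta Math.* 152 (1984).

[YY] C. Yang and W. Yang, Two characterizations of geometrically infinite actions on Gromov hyperbolic spaces, arXiv:2602.19529.
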